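\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\M}{\overline{\mathcal M}}
\newcommand{\Y}{{\mathcal Y}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\T}{{\mathcal T}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\head}[1]{\bigskip\noindent{\bf #1}}

\begin{document}

\title{Aspherical projective manifolds generate complex cobordism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hyperbolization shows that every closed manifold is cobordant to an aspherical one, but it destroys complex structures. We prove a counterpart in algebraic geometry (Theorem 2): in every dimension, the complex cobordism group is generated over $\ZZ$ by smooth projective varieties with contractible universal cover. In particular, asphericity imposes no congruences on Chern numbers beyond those of the Riemann--Roch theorem.

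The generators are products of branched covers of moduli spaces. These spaces parametrize cyclic covers of the line with several freely moving points. We compute the Milnor numbers of the branched covers in closed form, and prove that they are aspherical by adapting Dahmani's windmills (Theorem 1).
\end{abstract}

\maketitle

\noindent{\bf Introduction.}
The del Pezzo surface $\M_{0,5}$ has an abelian cover of degree $N^5$ branched to order $N$ along its ten lines \cite{H2}. For this cover
\[ c_1^2-2c_2=N^5\left(1-\frac{10}{N^2}\right). \]
When $N$ is large the cover is aspherical \cite{Pa}. When $N$ is close to $1$ in the $p$-adic sense, its Chern numbers are $p$-adically close to those of the rational surface $\M_{0,5}$. The two conditions are compatible, and this observation is the basis of the paper.

Milnor and Novikov proved that the complex cobordism ring $MU_*$ is generated by smooth projective varieties. The usual generators are rational, and can even be chosen toric \cite{SU}. At the other extreme, Gromov \cite{Gr} and Davis--Januszkiewicz \cite{DJ} proved that every closed manifold is cobordant to an aspherical one. Can generators of $MU_*$ be projective and aspherical at once?

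Over $\QQ$ they can, since by Hirzebruch's proportionality theorem \cite{H1} a compact ball quotient is cobordant to a non-zero multiple of $\PP^n$. We have not found the question treated over $\ZZ$, and the familiar aspherical varieties do not settle it. For instance, a generator in dimension $5$ must have odd Milnor number $s_5$. This number is zero for tori and for products. It is even for compact quotients of bounded symmetric domains, because it equals $6$ for $\PP^5$ and $-50$ for the quadric. It is also even for every smooth fibration in curves, by the divisibility of the class $\kappa_4$ \cite{GMT}.

Our main result (Theorem 2) is that the answer is positive in all dimensions. We construct aspherical projective manifolds depending on four integer parameters, and find their Milnor numbers by intersection theory on the universal curve (Theorem 1). For each dimension and each prime $p$, the parameters can then be chosen so that the Milnor number has the least possible $p$-adic valuation.

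The construction combines the branched covers of Kodaira and Hirzebruch with smooth level structures of the kind introduced by Looijenga \cite{Lo}. For the Deligne--Mumford spaces themselves, the fundamental groups of such covers were studied in \cite{AF,EF}. The group theory behind asphericity is Dahmani's: large powers of Dehn twists generate an increasing union of amalgams (\cite{Da}, see also \cite[Theorem 3.1]{DHS}). In those papers the application to mapping class groups takes the exponent divisible by a fixed integer, whereas we need exponents prime to $p$. We therefore give a complete proof of the required version in Appendix 1.

\head{1. Milnor numbers.}
Varieties are complex, and a smooth variety is {\em aspherical} if it is connected and its universal cover is contractible. For a complex vector bundle $V$, let $s_n(V)=n!\,\mathrm{ch}_n(V)$ be the sum of the $n$-th powers of its Chern roots. The {\em Milnor number} of a compact complex $n$-fold is $s_n(X)=\int_X s_n(T_X)$.

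Put $\eta(n)=p$ if $n+1$ is a power of a prime $p$, and $\eta(n)=1$ otherwise. We use the theorem of Milnor and Novikov in the following form (see \cite{St}). {\em The number $s_n$ is divisible by $\eta(n)$ on $MU_{2n}$, and any classes $x_n\in MU_{2n}$, $n\geq1$, with $s_n(x_n)=\pm\eta(n)$ generate the ring $MU_*$.}

Let $D=\sum D_i$ be a simple normal crossing divisor on $X$. The residue sequence
$0\to\Omega_X\to\Omega_X(\log D)\to\bigoplus\mathcal O_{D_i}\to0$ gives
\begin{equation}\label{log}
(-1)^n s_n(X)=\int_X s_n(\Omega_X(\log D))+\sum_i\int_X(-D_i)^n .
\end{equation}

\head{2. Cyclic covers with free points.}
Fix integers $b\geq0$ and $k\geq1$, and put
\[ m=b+3,\qquad n=b+k. \]
Let $r$ be either $1$ or a prime greater than $m$. The curve
\[ y^r=(x-x_1)\cdots(x-x_{m-1}) \]
is totally ramified over $x_1,\dots,x_{m-1},\infty$. Mark the $m$ points above these, and denote the genus by $h$ and a generator of the deck group by $\theta$.

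Let $B$ be the stack of admissible cyclic covers of this type \cite{ACV}. It is smooth and proper of dimension $b$, and maps to $\M_{0,m}$ with degree $1/r$. For $r=1$ it is $\M_{0,m}$. Since $r\nmid j$ for $0<j<m$ when $r>1$, each node of the rational curve has a single node above it. The smoothing parameters of these nodes are part of a local coordinate system on $B$, and their $r$-th powers are the smoothing parameters downstairs. Thus $B\to\M_{h,m}$ is an immersion transverse to the boundary strata. Put
\[ Y_j=B\times_{\M_{h,m}}\M_{h,m+j},\qquad Y=Y_k . \]
We call the $j$ additional points {\em free}. Forgetful maps are submersive on strata, so $Y$ is a smooth proper Deligne--Mumford stack of dimension $n$. Its boundary has normal crossings, with the smoothing parameters of the nodes as local equations. The map $Y_{j+1}\to Y_j$ is the universal curve. For $r=1$ we have $Y=\M_{0,n+3}$.

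We also need the topological description of $Y$ (see \cite{ACG,FM} for the background). Let $\Sigma$ be the surface underlying our curve, $P_0$ the set of $m$ ramification points, and $P\supset P_0$ the set of all $n+3$ marked points. Mapping classes fix each marked point. A {\em curve} on $(\Sigma,P)$ is an isotopy class of simple closed curves in $\Sigma\setminus P$ which is essential, that is, bounds no disc with at most one marked point. A {\em multicurve} is a set of pairwise disjoint curves, possibly empty, and $T_s$ is the Dehn twist about $s$.

Let $\pi\subset\Mod(\Sigma,P)$ be the preimage of the centralizer of $\theta$ in $\Mod(\Sigma,P_0)$. In the Teichm\"uller space of $(\Sigma,P)$, let $U$ be the preimage of the fixed locus of $\theta$ in the Teichm\"uller space of $(\Sigma,P_0)$. Then the interior of $Y$ is $[U/\pi]$. The curves pinched along the boundary of $Y$ are those which become inessential or $\theta$-invariant when the free points are forgotten. Denote this set of curves by $\Y$. It has two properties:

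(a) every curve in $\Y$ separates $\Sigma$, with at least two points of $P$ on each side, and distinct disjoint curves in $\Y$ induce different partitions of $P$;

(b) $T_s(\Y)=\Y$ for all $s\in\Y$.

Indeed, a $\theta$-invariant curve is the preimage of a curve on the $m$-punctured sphere. By the Riemann--Hurwitz formula, the genus of a side of $s\in\Y$ is determined by the number of points of $P_0$ on it. So two disjoint curves with the same partition bound an unmarked annulus, which proves (a). Property (b) holds because $T_s\in\pi$ and $\pi$ preserves $\Y$.

\head{3. Level structures.}
Let $N\geq3$ be an integer, required to be a power of $r$ if $r>1$. Put $\tau_s=T_s^N$. For distinct $x,y\in P$ consider
\[ V_{xy}=H_1\big(\Sigma\setminus(P\setminus\{x,y\}),\ \{x,y\};\ \ZZ/N\big). \]
Let $\Gamma\subset\pi$ be the kernel of the action on all the $V_{xy}$. Define
\[ X=X(b,k,r,N) \]
as the normalization of $Y$ in the finite cover $[U/\Gamma]\to[U/\pi]$.

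\medskip

{\bf Proposition.} {\em (i) The number $q=[\pi:\Gamma]/r$ is an integer whose prime factors divide $N$.

(ii) $X$ is a connected smooth projective variety. Local coordinates on $X$ are obtained from those on $Y$ by replacing each smoothing parameter with its $N$-th root.}

\medskip

{\em Proof.} We begin with (ii). Take a point of $Y$, with a marking under which the multicurve $\sigma\subset\Y$ is pinched. The local fundamental group of the interior of $Y$ is an extension of the automorphism group of this point by $\langle T_s:s\in\sigma\rangle$. We claim that it meets $\Gamma$ exactly in
\[ Z_\sigma:=\langle\tau_s: s\in\sigma\rangle. \]

An automorphism of the stable curve fixes all nodes and preserves all components, by (a). Suppose that it comes from $\Gamma$. Then it acts trivially on $H_1(\Sigma;\ZZ/N)$, which is the sum of the homology groups of the components. By Serre's lemma it is trivial on components of positive genus. It is trivial on rational components because it fixes three points on each.

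It remains to consider $\prod_{s\in\sigma}T_s^{a_s}$. This element fixes the classes of closed loops. To an arc from $x$ to $y$ it adds $\sum\pm a_s[s]$, summed over the curves of $\sigma$ separating $x$ from $y$. Up to sign, $[s]$ is the sum of the small loops around the points of $P\setminus\{x,y\}$ lying on the side of $x$. By (a), these sets of points form a strictly increasing chain of non-empty proper subsets of $P\setminus\{x,y\}$. The only relation among the small loops is that their sum is zero, so the classes $[s]$ are independent over $\ZZ/N$. Every $s$ separates some pair $x,y$. Hence the element lies in $\Gamma$ exactly when $N$ divides all the $a_s$.

The claim gives the local coordinates. The variety $X$ is projective because it is finite over the coarse moduli space of stable curves.

For (i), note that $V_{xy}$ has a filtration in which one quotient is $H_1(\Sigma;\ZZ/N)$ and the others are trivial $\pi$-modules. This settles the case $r=1$. Let $r>1$, and put $L=H_1(\Sigma\setminus P_0;\ZZ)$. Since $H_2(\ZZ/r;\ZZ)=0$, the group $L/(1-\theta)L$ embeds in the homology of the punctured sphere, so $\pi$ acts trivially on it. The operator $1-\theta$ commutes with $\pi$ and is nilpotent modulo $r$. Therefore $\pi$ acts unipotently on $L/rL$, and hence on $H_1(\Sigma;\ZZ/r)$. So $\pi/\Gamma$ is an $r$-group. It is non-trivial because $T_s\notin\Gamma$ for $s\in\Y$. \qed

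\head{4. The manifolds $X(b,k,r,N)$.}
Introduce the binomial coefficients
\[ A=\binom{2n+1}{n},\qquad E=\binom{n+k-1}{k-2}, \]
with $E=0$ when $k=1$.

\medskip

{\bf Theorem 1.} {\em The Milnor number of $X=X(b,k,r,N)$ is given by
\begin{equation}\label{main}
(-1)^n s_n(X)=q\left(r-\frac{rE+r^{-b}(A-E)}{N^n}\right).
\end{equation}
There is a number $N_0(b,k,r)$ such that $X$ is aspherical whenever $N\geq N_0$.}

\medskip

{\em Remarks.} (1) For $r=1$ the right-hand side is $q(1-A/N^n)$. For $n=2$ we recover the factor $1-10/N^2$ of the Introduction.

(2) As another check, take $b=0$ and $k=2$. Up to a gerbe, $Y$ is the square of a curve blown up at three points. At $N=1$ the bracket in (\ref{main}) equals $-9$, which is $c_1^2-2c_2$ of that surface.

\medskip

We prove the formula in the next section. Asphericity is proved in the appendices.

\head{5. Integration over the universal curve.}
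In this section all integrals over $B$ and $Y_j$ are multiplied by $r$. With this convention $B\to\M_{0,m}$ has degree $1$ and $X\to Y$ has degree $q$.

By the Proposition, $\Omega_X(\log)$ is pulled back from $Y$. Each boundary divisor $D$ of $Y$ is smooth by (a), and pulls back to $N$ times a smooth divisor. The first Chern class of its normal bundle is $-\psi-\psi'$, where $\psi,\psi'$ are the cotangent classes at the two branches of the node. So (\ref{log}) becomes
\begin{equation}\label{down}
(-1)^n s_n(X)=q\left(\int_Y s_n(\Omega_Y(\log))-N^{-n}\sum_D\int_D(\psi+\psi')^{n-1}\right).
\end{equation}

We use two standard facts \cite{ACG}. The first is that $\int_{\M_{0,j+3}}\psi_1^j=1$. The second is the string equation: forgetting a marked point other than $x$ pushes $\psi_x^a$ forward to $\psi_x^{a-1}$, or to zero if $a=0$. They imply
\begin{equation}\label{psi}
\int_{Y_j}\psi_x^{\,b+j}=
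\begin{cases} r^{-b} & \text{if $x$ is a ramification point,}\\
r & \text{if $x$ is a free point.}\end{cases}
\end{equation}
Indeed, in the first case the integral reduces to $B$, where $r\psi_x$ is pulled back from $\M_{0,m}$. In the second it reduces to the universal curve $Y_1$. There $\psi_x$ is the class of the relative logarithmic canonical bundle, which is pulled back under the map $Y_1\to\M_{0,m+1}$ of degree $r$.

The bundle $\Omega_Y(\log)$ is an extension of the cotangent line at the last free point by a bundle pulled back from $Y_{k-1}$. Since $\dim Y_{k-1}<n$, the first integral in (\ref{down}) equals $r$.

The divisors $D$ correspond to the partitions of $P$ with at least two points on each side. There are three kinds.

(i) One side consists of $j\geq2$ free points. Then $D=Y_{k-j+1}\times\M_{0,j+1}$, and the integral is $\binom{n-1}{j-2}\,r$. By the Vandermonde identity these divisors contribute
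\[ r\sum_j\binom kj\binom{n-1}{j-2}=rE. \]

(ii) One side consists of one ramification point and $j\geq1$ free points. Then $D=Y_{k-j}\times\M_{0,j+2}$, and the integral is $\binom{n-1}{j-1}\,r^{-b}$.

(iii) Each side contains at least two ramification points. Then $D$ lies over a boundary divisor $D_0$ of $B$. Forgetting the free points turns the integral into a combination of the numbers $\int_{D_0}\psi^a\psi'^{\,a'}$ with $a+a'=b-1$, with coefficients independent of $r$. Each of $D_0,\psi,\psi'$ is $1/r$ times the pull-back of the corresponding genus $0$ class. So the integral is $r^{-b}$ times its value at $r=1$.

The sum over $D$ is therefore $rE+r^{-b}E'$, with $E'$ independent of $r$. For $r=1$ we can compute the sum directly on $\M_{0,n+3}$:
\[ E+E'=\frac12\sum_{a=0}^{n-1}\binom{n+3}{a+2}\binom{n-1}{a}=\frac12\binom{2n+2}{n+1}=A. \]
This proves (\ref{main}).

\head{6. Aspherical generators.}
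We now state the main result.

\medskip

{\bf Theorem 2.} {\em For every $n$, the abelian group $MU_{2n}$ is generated by the classes of aspherical smooth projective varieties of dimension $n$. Products of the aspherical varieties $X(b,k,r,N)$ suffice.}

\medskip

{\bf Corollary 1.} {\em If a rational linear combination of Chern numbers is an integer on all aspherical smooth projective $n$-folds, then it is an integer on all closed stably complex manifolds of real dimension $2n$.}

\medskip

By the Hattori--Stong theorem \cite{St}, all integrality statements of the latter kind follow from the Riemann--Roch theorem.

Levine and Pandharipande \cite{LP} identify $MU_{2n}$ with the group generated by smooth projective $n$-folds modulo double point degenerations. This gives a purely algebraic form of the cobordism relation in Theorem 2.

\medskip

{\bf Corollary 2.} {\em Modulo double point relations, every smooth projective variety is an integer combination of aspherical smooth projective varieties.}

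\medskip

The result extends to manifolds with vector bundles.

\medskip

{\bf Corollary 3.} {\em If $Z$ is a product of projective spaces, then $MU_*(Z)$ is generated as a group by holomorphic maps from aspherical smooth projective varieties. The group $MU_*(BU(d))$ is generated by such varieties equipped with sums of $d$ holomorphic line bundles.}

\medskip

{\em Proof.} There is a birational morphism $\M_{0,n+3}\to\PP^n$ \cite{Ka}. Hence $X(0,n,1,N)$ maps to $\PP^n$ with degree $q$. Two large coprime values of $N$ give coprime degrees. Taking products, we see that the maps in question generate $H_*(Z;\ZZ)=MU_*(Z)\otimes_{MU_*}\ZZ$. By Theorem 2 their span is an $MU_*$-submodule, so by induction on the degree it is all of $MU_*(Z)$. The second statement follows because $(\PP^\infty)^d\to BU(d)$ is surjective on $MU_*$. \qed

\head{7. Proof of Theorem 2.}
Products of aspherical varieties are aspherical. By Section 1, it is enough to show that the Milnor numbers of the aspherical $n$-folds $X(b,k,r,N)$ have greatest common divisor $\eta(n)$. This is the content of the following lemma, in which $v_p$ is the $p$-adic valuation.

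\medskip

{\bf Lemma.} {\em Given $n\geq1$ and a prime $p$, there are $b,k,r$ with $b+k=n$, and arbitrarily large permitted values of $N$, for which $v_p(s_n(X))\leq v_p(\eta(n))$.}

\medskip

{\em Proof.} We always take $N$ prime to $p$, so that $q$ is prime to $p$. In the first three cases we take $b=0$, $k=n$, $r=1$, and have to control $v_p(1-AN^{-n})$. If $p$ divides $A$, this valuation is zero and there is nothing more to prove.

{\em Case 1: $p=2$, and $n+1$ is not a power of $2$.} By Kummer's theorem, $v_2\binom{2n+2}{n+1}$ is the number of ones in the binary expansion of $n+1$. This is at least two, so $A$ is even.

{\em Case 2: $p-1$ does not divide $n$.} We may assume $p\nmid A$. Let $N_1\equiv1$ modulo $p$, and let $N_2$ be a primitive root modulo $p$. The two values of $1-AN^{-n}$ differ modulo $p$, so one of them is a unit.

{\em Case 3: $n+1$ is a power of $p$.} Again assume $p\nmid A$. Let $N_1\equiv1$ and $N_2\equiv1+p$ modulo $p^2$. Since $p\nmid n$, the two values of $1-AN^{-n}$ differ modulo $p^2$. So one of them has valuation at most $1$.

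{\em Case 4: $p$ is odd, $p-1$ divides $n$, and $n+1=p^vu$ with $u>1$, $p\nmid u$.} Here $u\equiv1$ modulo $p-1$ and $u\neq p$, so $u\geq2p-1$. Put
\[ k=(p-1)p^v+2,\qquad b=n-k\geq p^{v+1}-3\geq0. \]
By Lucas' theorem,
\[ E=\binom{p^v(u+p-1)}{p^v(p-1)}\equiv\binom{u+p-1}{p-1}\equiv0\pmod p. \]
Let $r\neq p$ be a prime greater than $b+3$, and let $N$ be a large power of $r$. Then $N^n\equiv1$ modulo $p$. Also $r^{-b}\equiv r^2$, because $b\equiv-2$ modulo $p-1$. Formula (\ref{main}) now gives
\[ (-1)^ns_n(X)\equiv qr\,(1-rA)\pmod p. \]
By Dirichlet's theorem we can choose $r\equiv1$ or $r\equiv-1$ modulo $p$. Since $p$ is odd, one of these choices makes $1-rA$ a unit.

The four cases cover all pairs $(n,p)$. \qed

\head{8. Further comments.}

{\em On the cyclic covers.} The argument needs the parameter $r$. For $n=12$ and $p=3$ we have $A=\binom{25}{12}\equiv1$ modulo $3$. So with $r=1$ the Milnor number is divisible by $3$ for every $N$ prime to $3$, although $\eta(12)=13$. Passing to a cyclic cover rescales the two kinds of integrals in (\ref{psi}) by different powers of $r$, and this removes the cancellation.

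\medskip

{\em On single representatives.} Negative coefficients cannot be avoided in Theorem 2. An aspherical projective manifold contains no rational curves, so its canonical class is nef and $(-1)^nc_1^n\geq0$. We do not know whether every class is congruent, modulo any given integer, to the class of one connected aspherical projective manifold.

\section*{Appendix 1. Windmills}

Windmills are due to Dahmani--Guirardel--Osin \cite{DGO}. Running them through several colours in turn is Dahmani's idea \cite{Da}, which builds on the colourings and projection axioms of \cite{BBF}. We follow this scheme with a different notion of angle, chosen so that twists disjoint from a curve do not change the angles at that curve at all.

Fix $(\Sigma,P)$. Call a set $\Y$ of curves {\em admissible} if it has properties (a) and (b) of Section 2. For a set $\A$ of curves put $G(\A)=\langle\tau_s:s\in\A\rangle$. Two curves {\em cross} if their geometric intersection number $i(\cdot,\cdot)$ is positive. The {\em colour} of $s\in\Y$ is its partition of $P$. Mapping classes preserve colours, and distinct curves of $\Y$ with the same colour cross.

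For $t\in\Y$, let $\Y_t$ consist of the curves $s\neq t$ of $\Y$ disjoint from $t$. This set is again admissible. Its {\em height}, the largest size of a multicurve in it, is smaller than that of $\Y$.

\medskip

{\em Angles.} Let $t\in\Y$. A curve $u$ is {\em dual} to $t$ if $i(u,t)=2$. The {\em weight} of a chain $u_0,\dots,u_l$ of dual curves is $\sum_j(1+i(u_j,u_{j+1}))$. Let $\delta_t(u,u')$ be the least weight of a chain from $u$ to $u'$. The group $G(\Y_t)$ acts by isometries of this metric, so
\[ d_t(u,u')=\min_{g\in G(\Y_t)}\delta_t(u,gu') \]
is a pseudo-metric on the dual curves.

Let $x$ cross $t$, in minimal position. Take a subarc $a$ of $x$ made of two consecutive components of $x\setminus t$. If $a$ is not all of $x$, close it up by the arc of $t$ that misses its middle intersection point. The result is dual to $t$ by the bigon criterion. We call it a {\em shadow} of $x$ at $t$. A dual curve is its own only shadow. For a set $W$ of curves, let $d_t(W)$ be the $d_t$-diameter of the set of all shadows of those members of $W$ which cross $t$. Write $d_t(x,y)=d_t(\{x,y\})$. These quantities are $G(\Y)$-equivariant.

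Put $\kappa=21$. For $x,y$ crossing $t$ we have:

(A1) $d_t(x,y)\leq i(x,y)+9$.

(A2) If $s\in\Y$ crosses $t$ and $d_t(x,s)>\kappa$, then $x$ crosses $s$ and $d_s(x,t)\leq\kappa$.

(A3) $d_t(x,gy)=d_t(x,y)$ for $g\in G(\Y_t)$.

Property (A3) is built into the definition. For the others, represent all curves by geodesics. A shadow coincides with its defining arc outside a thin annulus around $t$. Inside the annulus it consists of two strands, each winding less than once, and two such strands meet at most twice. So shadows defined by arcs $a,a'$ satisfy
\begin{equation}\label{arcs}
\delta_t\leq 9+\#\{\text{transverse intersections of $a$ and $a'$}\}.
\end{equation}
This gives (A1).

Property (A2) is a form of Behrstock's inequality \cite{Be}, and we use Leininger's argument (see \cite{Ma}). By (\ref{arcs}), some arc $a\subset x$ defining a shadow at $t$ meets $s$ more than three times. It then contains an arc defining a shadow of $x$ at $s$, and that arc meets $t$ at most three times. This shadow is within $12$ of every shadow of $t$ at $s$, and within $9$ of every other shadow of $x$ at $s$. So $d_s(x,t)\leq21$.

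We say that $\Y$ {\em rotates by} $\Lambda$ if $d_t(u,\tau_t^eu)\geq\Lambda$ for all $t\in\Y$, all $u$ dual to $t$, and all $e\neq0$.

\medskip

{\em Unfolding.} A {\em windmill} is a pair $(\A,W)$ with the following properties. The set $\A$ is contained in $\Y$. The set $W$ consists of curves, and every curve crosses some member of $W$. Both sets are invariant under $H=G(\A)$.

Given a windmill and a colour $c$, put
\[ R=\{t\in\Y\setminus\A\ \text{of colour}\ c:\ d_t(W)>2\kappa\}, \]
\[ H'=G(\A\cup R),\qquad \A'=H'\cdot(\A\cup R),\qquad W'=H'\cdot W. \]
Then $(\A',W')$ is a windmill with group $H'$. Write $H_t$ for the stabilizer of $t$ in $H$.

\medskip

{\bf Lemma A.} {\em Suppose that $d_t(W)\leq\Theta$ for all $t\in\Y\setminus\A$, and that $\Y$ rotates by $\Lambda>\Theta+6\kappa$.

(i) $H'$ is the fundamental group of a star-shaped graph of groups. The centre carries $H$. There is one leaf for each $H$-orbit in $R$, with vertex group $H_t\times\langle\tau_t\rangle$ and edge group $H_t$.

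(ii) For $t\in\Y\setminus\A'$ we have $d_t(W')\leq4\kappa+\sup_{g\in H'}d_{gt}(W)$.}

\medskip

{\em Proof.} Suppose that $s\in R$ and that $t\in\Y$ crosses $s$. Since $d_s(W)>2\kappa$, some $x\in W$ has $d_s(x,t)>\kappa$. By (A2),
\begin{equation}\label{near}
\text{some $x\in W$ crosses $t$ and has } d_t(x,s)\leq\kappa.
\end{equation}

Let $\widehat H$ be the abstract fundamental group of the star. It maps onto $H'$, because $H_t$ commutes with $\tau_t$. Let $\T$ be its Bass--Serre tree, with base vertex $v_0$ fixed by $H$. Call the vertices $gv_0$ black, and label $gv_0$ by the set $gW$. Call the other vertices white, and label $g(H_t\times\langle\tau_t\rangle)$ by the curve $gt$. The neighbours of $gv_0$ are labelled bijectively by $gR$. So a geodesic between black vertices carries labels
\[ W_0,\ t_1,\ W_1,\ \dots,\ t_l,\ W_l,\qquad W_j=\tau_{t_j}^{e_j}W_{j-1},\quad e_j\neq0. \]
Consecutive curves $t_j$ are distinct and have the same colour, so they cross.

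At $t_j$, every shadow of $W_{j-1}$ is at distance at least $\Lambda-\Theta$ from every shadow of $W_j$. By (\ref{near}), the shadows of $t_{j-1}$ are within $\kappa$ of a shadow of $W_{j-1}$, and those of $t_{j+1}$ are within $\kappa$ of a shadow of $W_j$.

We claim that if $x\in W_0$ crosses $t_j$, then its shadows at $t_j$ are within $2\kappa$ of a shadow of $W_{j-1}$. This is clear for $j=1$. Assume it for $j$, and let $x$ cross $t_{j+1}$. If $d_{t_{j+1}}(x,t_j)>\kappa$, then by (A2) the curve $x$ crosses $t_j$ and $d_{t_j}(x,t_{j+1})\leq\kappa$. Shadows of $W_{j-1}$ and $W_j$ at $t_j$ would then be within $4\kappa$ of each other, which is impossible. So $d_{t_{j+1}}(x,t_j)\leq\kappa$, and the claim follows for $j+1$.

The same argument applies from the other end. Hence, whenever $x\in W_0$ and $y\in W_l$ both cross $t_j$,
\begin{equation}\label{large}
d_{t_j}(x,y)\geq\Lambda-\Theta-4\kappa>2\kappa.
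\end{equation}
In particular $W_l\neq W_0$ for $l\geq1$: otherwise we could take $x=y$ crossing $t_1$ and contradict (A1). So the kernel of $\widehat H\to H'$ fixes $v_0$, and is therefore trivial. This proves (i).

For (ii), let $x,y\in W'$ cross $t$, and choose a geodesic as above with $x\in W_0$ and $y\in W_l$. The curves $t_j$ lie in $\A'$, so they differ from $t$. If some $t_j$ is disjoint from $t$, replace $y$ by $\tau_{t_j}^{-e_j}y$. This shortens the geodesic, and by (A3) it does not change $d_t(x,y)$. So we may assume that all the $t_j$ cross $t$.

For each $j$, one of $d_t(x,t_j)$ and $d_t(y,t_j)$ is at most $\kappa$. Otherwise (A2) would give $d_{t_j}(x,y)\leq2\kappa$, against (\ref{large}). Let $j$ be the largest index with $d_t(x,t_j)\leq\kappa$, or $j=0$ if there is none. Then either $j=l$ or $d_t(y,t_{j+1})\leq\kappa$. By (\ref{near}), every shadow of $x$ or $y$ at $t$ is within $2\kappa$ of a shadow of $W_j$. So $d_t(x,y)\leq d_t(W_j)+4\kappa$. \qed

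\medskip

{\em Iteration.} Fix a finite set $\mu$ of curves which meets every orbit of $\Mod(\Sigma,P)$, and such that every curve crosses a member of $\mu$. Fix a finite symmetric generating set $S\ni1$ of $\Mod(\Sigma,P)$. Let $I$ bound the intersection numbers between curves of $\mu$ and curves of $S\mu$. Put
\[ K=2(I+9)+6\kappa,\qquad \Theta=(2^{|P|}+1)K. \]
These constants depend only on $(\Sigma,P)$. Assume that $\Y$ rotates by $\Lambda>\Theta+6\kappa$.

We use two kinds of initial windmill. Each has the form $(\A_0,\,G(\A_0)\cdot f\mu)$ for a mapping class $f$.

The {\em empty start} has $\A_0=\emptyset$ and $f=1$.

The {\em start at a curve $u$} has $\A_0=\{s\in\Y: i(s,u)=0\}$, with $f$ chosen so that $u\in f\mu$. Here $G(\A_0)$ fixes $u$, and every $t\in\Y\setminus\A_0$ crosses $u$.

In both cases (A1) gives $d_t(W)\leq2(I+9)$ for $t\in\Y\setminus\A_0$.

In round $j\geq1$, first enlarge $W$ by adding $H\cdot fS^j\mu$, where $H$ is the current group. Then unfold, taking the colours in cyclic order. Each added curve meets every curve of some translate of $\mu$ already in $W$ at most $I$ times. So the enlargement increases each $d_t(W)$ by at most $2(I+9)$.

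For a given colour, consider the supremum of $d_t(W)$ over the curves $t\in\Y\setminus\A$ of that colour. By Lemma A(ii), it grows by at most $K$ in each round. After a round of that colour it is at most $6\kappa$, by the definition of $R$. So it never exceeds $\Theta$, and Lemma A applies in every round.

We obtain sets $\A_0\subset\A_1\subset\cdots$ and groups $H_j=G(\A_j)$. Every curve eventually enters $W$. Once $W$ contains a curve $u$ dual to $t$ together with $\tau_tu$, we have $d_t(W)\geq\Lambda>\Theta$, and so $t\in\A$. Hence
\begin{equation}\label{union}
\bigcup_jH_j=G(\Y).
\end{equation}
Similarly, for every multicurve $\sigma\subset\Y$,
\begin{equation}\label{tori}
H_j\cap Z_\sigma=Z_{\sigma\cap\A_j}.
\end{equation}
Indeed, if an element of $H_j\cap Z_\sigma$ involves $\tau_t$, then the invariance of $W$ and (A3) give $d_t(W)\geq\Lambda$. So $t\in\A_j$.

It remains to verify the rotation hypothesis.

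\medskip

{\bf Lemma B.} {\em For every $\Lambda\geq1$ there is $N_0$ such that, for $N\geq N_0$, every admissible set rotates by $\Lambda$.}

\medskip

{\em Proof.} Heights are bounded, and we argue by induction on the height. There is nothing to prove for the empty set. Let $t\in\Y$, and let $u$ be dual to $t$.

The annular distance at $t$ between $u$ and $T_t^Mu$ is at least $|M|$ \cite[\S2.4]{MM}. The annular distance between two dual curves is bounded in terms of their intersection number, since there are finitely many configurations with a given intersection number. So for large $N$,
\begin{equation}\label{twist}
\delta_t(u,\tau_t^eu)\geq\Lambda\qquad\text{for all } e\neq0.
\end{equation}

By induction we may also assume that $\Y_t$ rotates by some $\Lambda'>9\Lambda+18+\Theta+6\kappa$. Write $d'_s$ for the angles defined by $\Y_t$. Run the iteration for $\Y_t$, starting at $u$.

Suppose that $d_t(u,\tau_t^eu)<\Lambda$ with $e\neq0$. Then there are $g\in G(\Y_t)$ and a chain
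\[ u=u_0,\ u_1,\ \dots,\ u_l=\tau_t^egu \]
of curves dual to $t$, of weight less than $\Lambda$. We simplify $g$ by bending the chain, as in the lifting arguments of \cite{DHS}.

Suppose that $g\in H_j\setminus H_{j-1}$ with $j\geq1$. In the tree of round $j$, the geodesic from $v_0$ to $gv_0$ begins with $v_0$, a white vertex labelled $s$, and a black vertex $\tau_s^av_0$. We claim that $s$ is disjoint from some curve of the chain.

Otherwise $d'_s(u_0,u_l)\leq9\Lambda$ by (A1), and $s$ also crosses $gu=\tau_t^{-e}u_l$. A regular neighbourhood of $t\cup gu$ is a four-holed sphere. The curve $s$ crosses $gu$, differs from $t$ and is disjoint from $t$. So it crosses a boundary curve of this sphere. That boundary curve is disjoint from both $gu$ and $u_l$, so $d'_s(u_l,gu)\leq18$. Thus $d'_s(u,gu)\leq9\Lambda+18$. This contradicts (\ref{large}) for $\Y_t$, and proves the claim.

Apply $\tau_s^{-a}$ to the part of the chain following a curve disjoint from $s$. We get a chain of dual curves with the same weight, in which $g$ is replaced by $\tau_s^{-a}g$. This element moves $v_0$ less than $g$ does. After finitely many steps $g\in H_{j-1}$, and eventually $g\in H_0$. But $H_0$ fixes $u$, so the resulting chain contradicts (\ref{twist}). \qed

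\section*{Appendix 2. The proof of asphericity}

Return to the set $\Y$ of Section 2, and put $G=G(\Y)$. By Lemma B, for large $N$ we can run the iteration of Appendix 1 from the empty start. It gives groups $1=H_0\subset H_1\subset\cdots$ whose union is $G$, by (\ref{union}).

Let $\overline U$ be the closure of $U$ in the augmented Teichm\"uller space, whose points are marked stable curves \cite{ACG}. Then $X=\overline U/\Gamma$. The space $\overline U$ is a union of strata $U_\sigma$, one for each multicurve $\sigma\subset\Y$, consisting of the curves in which exactly $\sigma$ is pinched. By Section 3, the stabilizer in $\Gamma$ of a point of $U_\sigma$ is $Z_\sigma$. Near such a point, $\overline U$ is a product of a ball and $|\sigma|$ copies of the universal cover of a punctured disc with the centre added.

Triangulate $X$ so that the closed boundary strata are subcomplexes. Give $\overline U$ the lifted cell structure and the corresponding CW topology. The elements $\tau_s$ are the meridians of the boundary of $X$. Hence $\pi_1(X)=\Gamma/G$, and the universal cover of $X$ is $\overline U/G$. It is enough to show that $\overline U/G$ is acyclic.

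\medskip

{\em Fixed sets.} Each stratum $U_\sigma$ is contractible. Indeed, forgetting the free points makes it a fibre bundle over the fixed locus of $\theta$ in a stratum for $(\Sigma,P_0)$. This locus is a product of Teichm\"uller spaces of punctured spheres. The fibres are products of Teichm\"uller spaces and of fibres of forgetful maps between Teichm\"uller spaces, so they are contractible too.

Let $\overline U_\sigma=\bigcup_{\sigma'\supset\sigma}U_{\sigma'}$. By the local product description, the open stars in $\overline U_\sigma$ have contractible intersections with $U_\sigma$. So $U_\sigma\subset\overline U_\sigma$ is a homotopy equivalence, and $\overline U_\sigma$ is contractible.

A subgroup $L\subset G$ has a fixed point in $\overline U$ exactly when it lies in some $Z_\sigma$. If $\sigma$ is the smallest such multicurve, then the fixed set of $L$ is $\overline U_\sigma$. Thus every fixed set is empty or contractible.

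We use the equivariant Whitehead theorem \cite{Lu}: an equivariant map of equivariant CW complexes is an equivariant homotopy equivalence if it is a homotopy equivalence on the fixed set of every subgroup.

\medskip

{\em The induction.} The space $\overline U/H_0=\overline U$ is contractible. Put $H=H_j$ and $H'=H_{j+1}$, and let $\T$ be the tree of Lemma A. We show that $\overline U/H'$ is homotopy equivalent to $\overline U/H$.

By (\ref{tori}), the stabilizer in $H'$ of a point of $\overline U$ is generated by finitely many commuting elements $\tau_s$ with $s\in\A_{j+1}$. Each of them is conjugate into a vertex group, so they have a common fixed point in $\T$. Non-empty fixed sets in a tree are contractible. Hence $\overline U\times\T\to\overline U$ is an $H'$-homotopy equivalence. The quotient $(\overline U\times\T)/H'$ is obtained from $\overline U/H$ by attaching the mapping cylinders of the maps
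\begin{equation}\label{leaf}
\overline U/H_t\longrightarrow\overline U/(H_t\times\langle\tau_t\rangle)
\end{equation}
along their sources, one for each leaf of the star. So it suffices to show that (\ref{leaf}) is a homotopy equivalence.

Let $L\subset H_t\times\langle\tau_t\rangle$ have non-empty fixed set $\overline U_\sigma$. Since $\tau_t$ commutes with $L$, it preserves $\sigma$, and so no curve of $\sigma$ crosses $t$. The fixed set of $L$ in $\overline U_{\{t\}}$ is then $\overline U_{\sigma\cup\{t\}}$, which is contractible. Hence the inclusion $\overline U_{\{t\}}\subset\overline U$ is an $(H_t\times\langle\tau_t\rangle)$-homotopy equivalence. We may therefore replace $\overline U$ by $\overline U_{\{t\}}$ in (\ref{leaf}). The map then becomes the identity, because $\tau_t$ acts trivially on $\overline U_{\{t\}}$.

So every $\overline U/H_j$ is contractible. The cellular chain complex of $\overline U/G$ is the direct limit of their chain complexes, and is therefore acyclic. Since $\overline U/G$ is simply connected, it is contractible. This completes the proof of Theorem 1. \qed

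\begin{thebibliography}{GMT}

\bibitem[ACV]{ACV} D. Abramovich, A. Corti, A. Vistoli, {\em Twisted bundles and admissible covers.} Comm. Algebra 31 (2003).

\bibitem[AF]{AF} J. Aramayona, L. Funar, {\em Quotients of the mapping class group by power subgroups.} Bull. London Math. Soc. 51 (2019).

\bibitem[ACG]{ACG} E. Arbarello, M. Cornalba, P. Griffiths, {\em Geometry of algebraic curves, II.} Springer, 2011.

\bibitem[Be]{Be} J. Behrstock, {\em Asymptotic geometry of the mapping class group and Teichm\"uller space.} Geom. Topol. 10 (2006).

\bibitem[BBF]{BBF} M. Bestvina, K. Bromberg, K. Fujiwara, {\em Constructing group actions on quasi-trees and applications to mapping class groups.} Publ. Math. IH\'ES 122 (2015).

\bibitem[Da]{Da} F. Dahmani, {\em The normal closure of big Dehn twists and plate spinning with rotating families.} Geom. Topol. 22 (2018); arXiv:1703.08968.

\bibitem[DGO]{DGO} F. Dahmani, V. Guirardel, D. Osin, {\em Hyperbolically embedded subgroups and rotating families in groups acting on hyperbolic spaces.} Mem. Amer. Math. Soc. 245 (2017).

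\bibitem[DHS]{DHS} F. Dahmani, M. Hagen, A. Sisto, {\em Dehn filling Dehn twists.} Proc. Roy. Soc. Edinburgh A 151 (2021); arXiv:1812.09715.

\bibitem[DJ]{DJ} M. Davis, T. Januszkiewicz, {\em Hyperbolization of polyhedra.} J. Differential Geom. 34 (1991).

\bibitem[EF]{EF} P. Eyssidieux, L. Funar, {\em Orbifold K\"ahler groups related to mapping class groups.} arXiv:2112.06726.

\bibitem[FM]{FM} B. Farb, D. Margalit, {\em A primer on mapping class groups.} Princeton University Press, 2012.

\bibitem[GMT]{GMT} S. Galatius, I. Madsen, U. Tillmann, {\em Divisibility of the stable Miller--Morita--Mumford classes.} J. Amer. Math. Soc. 19 (2006).

\bibitem[Gr]{Gr} M. Gromov, {\em Hyperbolic groups.} In: Essays in group theory, Springer, 1987.

\bibitem[H1]{H1} F. Hirzebruch, {\em Automorphe Formen und der Satz von Riemann--Roch.} In: Symposium internacional de topolog\'{\i}a algebraica, Mexico, 1958.

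\bibitem[H2]{H2} F. Hirzebruch, {\em Arrangements of lines and algebraic surfaces.} In: Arithmetic and geometry II, Birkh\"auser, 1983.

\bibitem[Ka]{Ka} M. Kapranov, {\em Veronese curves and Grothendieck--Knudsen moduli space $\overline M_{0,n}$.} J. Algebraic Geom. 2 (1993).

\bibitem[LP]{LP} M. Levine, R. Pandharipande, {\em Algebraic cobordism revisited.} Invent. Math. 176 (2009).

\bibitem[Lo]{Lo} E. Looijenga, {\em Smooth Deligne--Mumford compactifications by means of Prym level structures.} J. Algebraic Geom. 3 (1994).

\bibitem[Lu]{Lu} W. L\"uck, {\em Survey on classifying spaces for families of subgroups.} Progr. Math. 248, Birkh\"auser, 2005.

\bibitem[Ma]{Ma} J. Mangahas, {\em Uniform uniform exponential growth of subgroups of the mapping class group.} Geom. Funct. Anal. 19 (2010).

\bibitem[MM]{MM} H. Masur, Y. Minsky, {\em Geometry of the complex of curves II: hierarchical structure.} Geom. Funct. Anal. 10 (2000).

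\bibitem[Pa]{Pa} D. Panov, {\em Complex surfaces with CAT(0) metrics.} Geom. Funct. Anal. 21 (2011).

\bibitem[SU]{SU} G. Solomadin, Yu. Ustinovskiy, {\em Projective toric polynomial generators in the unitary cobordism ring.} Sb. Math. 207 (2016).

\bibitem[St]{St} R. Stong, {\em Notes on cobordism theory.} Princeton University Press, 1968.

\end{thebibliography}

\end{document}
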